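\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\BMO}{\mathrm{BMO}}
\newcommand{\one}{\mathbf 1}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Err}{\mathrm{Err}}

\title[Muckenhoupt's theorem without doubling]{Muckenhoupt's Theorem without Doubling:\\ Weights and Commutators for Laplacians with Drift}
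\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 42B25, 47A60; Secondary 42B20, 47D07, 58J35}
\keywords{Laplacian with drift, non-doubling measure, Muckenhoupt weights, maximal operator, functional calculus, Riesz transform, commutators}

\begin{document}
\begin{abstract}
We prove a Muckenhoupt theorem for every symmetric sub-Markovian semigroup, and hence for the Laplacian with any gradient drift on any complete manifold. If the semigroup is uniformly bounded on $L^p(w)$, then on $L^p(w^\theta)$, for every $0<\theta<1$, its maximal operator is bounded and its generator has a bounded $H^\infty$ calculus of angle less than $\pi/2$. No doubling condition or kernel estimate is assumed. The Laplacian with constant drift shows that $\theta=1$ cannot be allowed. We deduce weighted estimates for the Riesz transform, and commutator estimates for a space of symbols which is BMO on $\R^n$ and local BMO for a constant drift. We also remove contractivity from Stein's maximal and multiplier theorems: a positive self-adjoint semigroup that is uniformly bounded on $L^q$, $q<2$, satisfies both on $L^p$ for all $q<p<q'$.
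\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

Let $M$ be a complete Riemannian manifold and let $V\in C^\infty(M)$ be real. The Laplacian with drift $\nabla V$ and its measure are
\begin{equation}\label{eq:drift}
 \cL=-\Delta-\nabla V\cdot\nabla,\qquad d\mu=e^V\,d\mathrm{vol}.
\end{equation}
This operator is nonnegative and self-adjoint on $L^2(\mu)$. We write $T_t=e^{-t\cL}$ for its heat semigroup and $R=\nabla\cL^{-1/2}$ for its Riesz transform. The model case is the constant drift on $\R^n$,
\begin{equation}\label{eq:model}
 \cL=-\Delta-2\partial_1,\qquad d\mu=e^{2x_1}\,dx,
\end{equation}
where $\mu$ already grows exponentially.

Much of the unweighted $L^p$ theory is known to need no geometry. Stein~\cite{Stein} proved maximal and multiplier theorems for all symmetric diffusion semigroups, and these were sharpened in~\cite{Cowling,CD}. For the Riesz transform of \eqref{eq:model}, see~\cite{LM,LSW,Muk}. Recently Chen, Jiang, Li and Li~\cite{CJLL}, using the method of Ouyang, Spector and Stockdale~\cite{OSS}, showed that $R$ is always bounded on $L^p(\mu)$ for $1<p\le2$.

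The weighted theory is much less complete. On $\R^n$ it rests on Muckenhoupt's theorem~\cite{Mu}: if the averages at each single scale are bounded on $L^p(w)$, uniformly in the scale, then so is their supremum. Weighted bounds for singular integrals follow, and they imply the commutator theorem of Coifman, Rochberg and Weiss~\cite{CRW}. This theory extends to doubling spaces with suitable heat kernel bounds; see Auscher and Martell~\cite{AM3,AM4}. Without doubling, the condition on balls no longer describes the good weights, as the case of trees shows~\cite{OR}. The general results known to us assume instead a pointwise condition such as
\begin{equation}\label{eq:pointwise}
 \sup_{t>0}\|T_tw\cdot T_t(w^{-1})\|_\infty<\infty .
\end{equation}
It was introduced by Petermichl and Volberg~\cite{PV}. Under this condition and some technical assumptions, Domelevo, Kriegler and Petermichl~\cite{DKP} obtained an $H^\infty$ calculus on $L^2(w)$ for Markov semigroups. The Riesz transform under a curvature assumption is treated in~\cite{DPS}.

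Condition \eqref{eq:pointwise} is far from necessary. For \eqref{eq:model} it fails for every weight $e^{\varepsilon x_1}$, $\varepsilon\ne0$. On the other hand, Bui and Ly~\cite{BL} proved that the commutators of the Riesz transforms of \eqref{eq:model} are bounded exactly when the symbol lies in a local BMO space. This space contains $x_1$, and for $n\ge2$ it differs from the dual of their Hardy space. This raises the question of which weights and which symbols are the right ones in general.

Our purpose is to show that Muckenhoupt's original principle answers this question, up to an arbitrarily small power of the weight. Let $L$ be the generator of any symmetric sub-Markovian semigroup $T_t=e^{-tL}$, and let $1<p<\infty$. We prove that
\begin{equation}\label{eq:intro-hyp}
 \sup_{t>0}\|T_t\|_{L^p(w)\to L^p(w)}<\infty
\end{equation}
implies, for every $0<\theta<1$,
\begin{equation}\label{eq:intro-main}
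 \Big\|\sup_{t>0}|T_tf|\Big\|_{L^p(w^\theta)}\lesssim\|f\|_{L^p(w^\theta)},
 \qquad
 \|m(L)f\|_{L^p(w^\theta)}\lesssim\|m\|_\infty\|f\|_{L^p(w^\theta)} .
\end{equation}
Here $m$ is any bounded holomorphic function on a fixed sector of half-angle less than $\pi/2$. The constants depend only on $p$, $\theta$ and the bound in \eqref{eq:intro-hyp}. See Theorem~\ref{thm:main}, where only the resolvents are assumed to be bounded.

The result is sharp in two ways. Each estimate in \eqref{eq:intro-main} implies \eqref{eq:intro-hyp} for $w^\theta$. Moreover, both estimates can fail for $\theta=1$, and the operator \eqref{eq:model} is a counterexample; see Proposition~\ref{prop:model}. On $\R^n$ the loss is invisible, because every $A_p$ weight is a power $\theta<1$ of another one.

We next consider the Riesz transform of \eqref{eq:drift}. Let $1<s<2$ and suppose that \eqref{eq:intro-hyp} holds with $p=s/(2-s)$. Theorem~\ref{thm:riesz} states that
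\[
 \|Rf\|_{L^s(w^\theta)}\lesssim\|f\|_{L^s(w^\theta)},\qquad 0<\theta<1-\tfrac s2 .
\]
This is the range of weights obtained in~\cite{AM4} under doubling and a Gaussian upper bound, and we need neither assumption.

These estimates lead to a space of symbols $\BMO_L$, which consists of the multiples of logarithms of weights satisfying \eqref{eq:intro-hyp}. We show that $b\in\BMO_L$ if and only if the $k$-th commutators of $b$ with the functional calculus of $L$ have norms at most $k!\,C^k$. For such $b$, the commutators with $R$ are bounded on $L^p(\mu)$, $1<p<2$, on every complete manifold. See Theorem~\ref{thm:comm}. For \eqref{eq:model}, $\BMO_{\cL}$ is the local BMO space of~\cite{BL}. We do not prove a converse for $[b,R]$ in this generality.

Finally, the main theorem has an unweighted consequence. The general maximal and multiplier theorems~\cite{Stein,Akcoglu,CW,Cowling} all require the semigroup to be \emph{contractive} on $L^p$. For semigroups that are only bounded, such as Schr\"odinger semigroups with negative potentials, the available substitutes use doubling and off-diagonal estimates~\cite{BK}. In general, regularity properties do not extrapolate from $L^2$ to $L^p$~\cite{Fackler}. We prove that if $T_t$ is self-adjoint, preserves positivity, and is uniformly bounded on $L^q$ for some $1\le q<2$, then both theorems hold on $L^p$ for all $q<p<q'$. See Theorem~\ref{thm:general}.

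The difficulty is that there are no balls, so no covering lemma is available to combine different scales. We reduce the problem to a statement about two sets. If $\one_E(I+tL)^{-1}\one_F$ has norm at most $\delta$ for each $t$, then the corresponding maximal operator has restricted weak type norm at most $\delta$ times a power of $\log(1/\delta)$. To prove this, we use scales separated by a large power of $1/\delta$. By symmetry, a cutoff built at one scale is then almost constant at all smaller scales, so a stopping time argument can be carried out with a negligible error. The functional calculus follows from a good-$\lambda$ inequality. Both steps are modelled on martingale arguments~\cite{BG,Garsia}.

Section~\ref{sec:weights} contains the statement of the main theorem and some preliminary estimates. The maximal operator is treated in Section~\ref{sec:maximal} and the functional calculus in Section~\ref{sec:calculus}. Section~\ref{sec:riesz} concerns Riesz transforms, commutators and the constant drift. In Section~\ref{sec:general} we remove the sub-Markov property.

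We write $|E|=\mu(E)$, $\|\cdot\|_p$ for the norm of $L^p(\mu)$, and $L^p(w)=L^p(w\,d\mu)$. The letter $C$ denotes constants that never depend on the space or on the semigroup, unless stated otherwise.

\section{Weights associated with a semigroup}\label{sec:weights}

Let $(X,\mu)$ be a standard $\sigma$-finite measure space and let $L$ be a nonnegative self-adjoint operator on $L^2(\mu)$. Until Section~\ref{sec:general} we assume that $T_t=e^{-tL}$ is sub-Markovian, that is, $0\le T_tf\le1$ whenever $0\le f\le1$. Put
\[
 A_t=(I+tL)^{-1}=\frac1t\int_0^\infty e^{-s/t}T_s\,ds,\qquad
 A^*f=\sup_{t>0}A_t|f|,\qquad T^*f=\sup_{t>0}|T_tf| .
\]
The operators $T_t$ and $A_t$ are given by sub-probability kernels and are contractions on every $L^p(\mu)$. Let $\Sigma_\omega=\{z\ne0:|\arg z|<\omega\}$. For $m\in H^\infty(\Sigma_\omega)$ we define $m(L)$ by the spectral theorem, taking for $m(0)$ any number of modulus at most $\|m\|_\infty$.

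We use three classical results.
\begin{enumerate}[label=(\Alph*)]
\item $A^*$ is of weak type $(1,1)$ and is bounded on $L^r(\mu)$ for $1<r\le\infty$, with constants depending only on $r$ \cite[Chapter VIII]{DS}.
\item If $1<r<\infty$ and $\omega>\pi|\frac12-\frac1r|$, then $\|m(L)\|_{r\to r}\le C_{r,\omega}\|m\|_{H^\infty(\Sigma_\omega)}$ \cite{Cowling}.
\item A linear operator with norm $N_0$ on $L^r(\mu)$ and $N_1$ on $L^q(w)$ has norm at most $N_0^{1-\theta}N_1^\theta$ on $L^p(w^{\theta p/q})$, where $1/p=(1-\theta)/r+\theta/q$ \cite{SW}.
\end{enumerate}

\subsection{The main theorem}

A weight is a measurable function $w:X\to(0,\infty)$. Operator norms on $L^p(w)$ are computed on $L^2(\mu)\cap L^p(w)$.

\begin{definition}
For $1\le p<\infty$, set $[w]_p=\sup_{t>0}\|A_t\|_{L^p(w)\to L^p(w)}$. We write $w\in\cA_p(L)$ if $[w]_p<\infty$.
\end{definition}

Clearly \eqref{eq:intro-hyp} implies $w\in\cA_p(L)$. For $1<p<\infty$, duality gives $[w^{1-p'}]_{p'}=[w]_p$, and (C) gives $[w^\theta]_p\le[w]_p^\theta$ for $0\le\theta\le1$. For $L=-\Delta$ on $\R^n$ we obtain the usual class $A_p$. Condition \eqref{eq:pointwise} implies $w\in\cA_2(L)$, as one sees by applying the Cauchy--Schwarz inequality to each factor in $\langle T_{2t}f,g\rangle=\int T_tf\,T_tg\,d\mu$.

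\begin{theorem}\label{thm:main}
Let $1<p<\infty$, $0<\theta<1$ and $[w]_p\le N$. There are $\omega=\omega(p,\theta)<\pi/2$ and $C=C(p,\theta,N)$ such that, for all $f\in L^2(\mu)\cap L^p(w^\theta)$ and $m\in H^\infty(\Sigma_\omega)$,
\begin{align}
 \|T^*f\|_{L^p(w^\theta)}&\le C\|f\|_{L^p(w^\theta)},\label{eq:max}\\
 \|m(L)f\|_{L^p(w^\theta)}&\le C\|m\|_{H^\infty(\Sigma_\omega)}\|f\|_{L^p(w^\theta)} .\label{eq:calc}
\end{align}
\end{theorem}

\begin{remark}\label{rem:eps}
It suffices to prove the theorem for $L+\varepsilon$, uniformly in $\varepsilon>0$. Indeed,
\[
 (I+t(L+\varepsilon))^{-1}=(1+t\varepsilon)^{-1}A_{t/(1+t\varepsilon)},
\]
so the hypothesis is inherited by $L+\varepsilon$. Estimate \eqref{eq:max} passes to the limit by monotone convergence. For \eqref{eq:calc}, apply it to $m(z)z/(z+\eta)$, let $\varepsilon\to0$ and then $\eta\to0$, and use convergence in $L^2(\mu)$ and Fatou's lemma. The projection onto $\ker L$ is the strong limit of $A_t$ as $t\to\infty$, so it is bounded too.

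In Sections~\ref{sec:maximal} and~\ref{sec:calculus} we may therefore assume that $T_t1\le e^{-\varepsilon t}$ for some $\varepsilon>0$. Then $L\ge\varepsilon$, and $A_t1\to0$ uniformly as $t\to\infty$.
\end{remark}

\subsection{Preliminary estimates}

Let $\cE(h_1,h_2)=\langle L^{1/2}h_1,L^{1/2}h_2\rangle$ and $\cE(h)=\cE(h,h)$. The functions in the next two lemmas are real.

\begin{lemma}\label{lem:form}
\begin{enumerate}[label=\rm(\roman*)]
\item If $\Psi(0)=0$ and $|\Psi(x)-\Psi(y)|\le\sum_ic_i|x_i-y_i|$, then
\[
 \cE(\Psi(h_1,\dots,h_n))^{1/2}\le\sum_ic_i\,\cE(h_i)^{1/2}.
\]
\item $\iint|h(x)-h(y)|^2A_t(x,dy)\,d\mu(x)\le2t\,\cE(h)$.
\item If $t_{k+1}\ge2t_k$ for all $k$, then $\sum_kt_k\cE(A_{t_k}h)\le C\|h\|_2^2$.
\item If $h$ is in the domain of $L$ and $c\ge0$, then $(h-c)_+\le A_t\big(\one_{\{h>c\}}(I+tL)h\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a symmetric sub-Markovian operator $P$, the pairing $\langle(I-P)h_1,h_2\rangle$ equals
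\begin{equation}\label{eq:BD}
 \frac12\iint\big(h_1(x)-h_1(y)\big)\big(h_2(x)-h_2(y)\big)P(x,dy)\,d\mu(x)+\int(1-P1)h_1h_2\,d\mu .
\end{equation}
Take $P=T_s$, divide by $s$ and let $s\to0$ to get (i). Take $P=A_t$ and use $I-A_t\le tL$ to get (ii). Part (iii) follows from the spectral theorem.

Part (iv) is Kato's inequality. Put $h_1=(h-c)_+$. Since $T_sh_1\ge\max(0,T_sh-c)$, we have $(I-T_s)h_1\le\one_{\{h>c\}}(I-T_s)h$. Apply $A_t$, divide by $s$ and let $s\to0$. This gives $LA_th_1\le A_t(\one_{\{h>c\}}Lh)$. Now use $h_1=A_th_1+tLA_th_1$ and $h_1\le\one_{\{h>c\}}h$.
\end{proof}

The next lemma says that the averages of a function rarely jump from one scale to the next.

\begin{lemma}\label{lem:jumps}
Let $\Lambda\ge2$ and $t_k=\Lambda^kt_0$. Let $f\in L^1(\mu)$ with $0\le f\le1$, and let $\alpha>0$. Put $a_k=\alpha+A_{t_k}f$ and
\[
 Z_k(\gamma)=\{|\log(a_k/a_{k+1})|>\gamma\},\qquad0<\gamma\le1 .
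\]
Then
\[
 \sum_{k\in\Z}\int_{Z_k(\gamma)}a_k\,d\mu\le8\gamma^{-2}\log(1+1/\alpha)\|f\|_1 .
\]
\end{lemma}

\begin{proof}
Let $u_k=A_{t_k}f$ and $\Phi(s)=\int_0^s\log(1+r/\alpha)\,dr$, so that $\Phi''(s)=1/(s+\alpha)$. By Taylor's formula,
\[
 \Phi(u_k)-\Phi(u_{k+1})-\Phi'(u_{k+1})(u_k-u_{k+1})
 \ge\frac{(a_k-a_{k+1})^2}{2\max(a_k,a_{k+1})}\ge\frac{\gamma^2}8\,a_k\one_{Z_k(\gamma)} .
\]
The resolvent identity gives $u_k-u_{k+1}=(\Lambda-1)(I-A_{t_k})u_{k+1}$. Since $\Phi'$ is increasing and $\Phi'(0)=0$, formula \eqref{eq:BD} shows that $\int\Phi'(u_{k+1})(u_k-u_{k+1})\,d\mu\ge0$. Integrate and sum in $k$. The sum telescopes, and $0\le\int\Phi(u_k)\,d\mu\le\log(1+1/\alpha)\|f\|_1$.
\end{proof}

We now reduce weighted estimates to estimates between level sets of the weight. Given $w$, put $X_k=\{2^k\le w<2^{k+1}\}$. If $[w]_p\le N$, then
\begin{equation}\label{eq:levels}
 \|\one_{X_k}A_t(\one_{X_l}h)\|_p^p\le2N^p\,2^{-(k-l)}\|h\|_p^p,\qquad t>0 .
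\end{equation}

\begin{lemma}\label{lem:levels}
Let $1<p_0<p<p_1<\infty$ and $0<\theta<\kappa$. Let $S$ be a sublinear operator that is bounded on $L^{p_0}(\mu)$, $L^{p_1}(\mu)$ and $L^2(\mu)$. Put $B=\kappa/\min(p-p_0,p_1-p)$. Suppose that
\begin{equation}\label{eq:rwt}
 |\{x\in X_k:|S\one_F(x)|>\alpha\}|\le C_0\,2^{-\kappa j}\alpha^{-p}|F|
\end{equation}
whenever $j=k-l\ge1$, $F\subset X_l$ has finite measure, and $2^{-Bj}\le\alpha\le2^{Bj}$. Then $S$ is bounded on $L^p(w^\theta)$, with a bound depending only on the exponents and constants in the hypotheses.
\end{lemma}

\begin{proof}
For the remaining values of $\alpha$, \eqref{eq:rwt} follows from Chebyshev's inequality in $L^{p_0}$ or $L^{p_1}$. Fix $\theta<\kappa'<\kappa$. Take geometric means of \eqref{eq:rwt} with these two Chebyshev bounds, giving most of the weight to \eqref{eq:rwt}. We find that $\one_{X_k}S\one_{X_l}$ is of restricted weak type at an exponent on each side of $p$, with norm at most $C2^{-\kappa'j/p}$. By the Marcinkiewicz theorem \cite[Theorem 1.4.19]{Gra}, the same bound holds for its norm on $L^p(\mu)$. For $k\le l$ we use the boundedness of $S$ on $L^p(\mu)$. Hence, for simple $f$ supported in finitely many $X_l$,
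\[
 2^{\theta k/p}\|\one_{X_k}Sf\|_p\le C\sum_l2^{\theta(k-l)/p}\min\big(1,2^{-\kappa'(k-l)/p}\big)\,2^{\theta l/p}\|\one_{X_l}f\|_p .
\]
Young's inequality on $\Z$ gives the estimate for such $f$. The general case follows by approximation in $L^2(\mu)\cap L^p(w^\theta)$.
\end{proof}

\section{The maximal operator}\label{sec:maximal}

The following proposition takes the place of a covering lemma.

\begin{proposition}\label{prop:twosets}
Let $1<p<\infty$ and $0<\delta\le1/2$. Let $E,F\subset X$ with $|F|<\infty$, and suppose that
\begin{equation}\label{eq:single}
 \|\one_EA_t(\one_Fh)\|_p\le\delta\|h\|_p\qquad\text{for all $t>0$ and all $h$.}
\end{equation}
Then, for all $\alpha>0$,
\[
 |\{x\in E:A^*\one_F(x)>\alpha\}|\le C_p\,\log^{p+4}(1/\delta)\,(\delta/\alpha)^p\,|F| .
\]
\end{proposition}

\begin{proof}
Constants in this proof depend only on $p$, and integrals are taken with respect to $\mu$. Put $f=\one_F$ and $\ell=\log(1/\delta)$. We estimate the set where $A^*f>400\alpha$. By (A) and $A^*f\le1$, we may assume that $\delta^{p'}\le\alpha\le1$. We use three parameters,
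\[
 \beta=C_1\delta^p\alpha^{1-p},\qquad M=\lceil C_2\ell\rceil,\qquad K=\lceil C_3\ell\rceil,
\]
where $C_1,C_2,C_3\ge1$ are large and are chosen in this order. Put $\Lambda=2^K$.

On nonnegative functions, $A_s\le2A_t$ for $t/2\le s\le t$. Hence $A^*f\le2\sup_{j\in\Z}A_{2^j}f$. Split the indices $j$ into $K$ residue classes. By monotone convergence, it suffices to prove that, for any $t_0>0$,
\begin{equation}\label{eq:goal}
 \Big|\Big\{x\in E:\sup_{k\ge0}u_k(x)>200\alpha\Big\}\Big|\le C\ell^{p+3}(\delta/\alpha)^p|F|,
\end{equation}
where $t_k=\Lambda^kt_0$, $A_k=A_{t_k}$ and $u_k=A_kf$. Below, sums over $k$ run over $k\ge0$.

Let $a_k=\alpha+u_k$ and $\gamma=1/M$. The set in \eqref{eq:goal} is contained in $E_1\cup E_2$, where
\begin{align*}
 E_1&=\{x\in E:a_k(x)>e^{2\gamma}a_{k+1}(x)\text{ for some }k\ge0\},\\
 E_2&=\Big\{x\in E\setminus E_1:\sup_{k\ge0}u_k(x)>200\alpha\Big\}.
\end{align*}
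Put $g=\one_{E_2}$, $y_k=A_kg$ and $a_k'=\beta+y_k$. By (A), $|E_2|\le C|F|/\alpha$.

Let $Z_k(\cdot)$ be the sets of Lemma~\ref{lem:jumps} for $(f,\alpha)$, and let $Z_k'(\cdot)$ be those for $(g,\beta)$. Write $Z_k=Z_k(1/10)$, $Z_k'=Z_k'(1/10)$, $d_k=a_k\one_{Z_k}$ and $d_k'=a_k'\one_{Z_k'}$. Since $\alpha\ge\delta^{p'}$ and $\beta\ge\delta^p$, the lemma gives
\begin{equation}\label{eq:d}
 \sum_{k\in\Z}\int d_k\le C\ell|F|,\qquad\sum_{k\in\Z}\int d_k'\le C\ell|E_2| .
\end{equation}
By the definition of these sets,
\begin{equation}\label{eq:step}
 a_k\le2a_{k+1}+d_k,\qquad a_k'\le2a_{k+1}'+d_k' .
\end{equation}

Call a sequence $(\zeta_k)$ of functions with values in $[0,1]$ \emph{regular} if $\sum_kt_k\cE(\zeta_k)\le\delta^{-C}|F|$, with $C$ independent of $K$. By Lemma~\ref{lem:form}(iii), $(u_k)$ and $(y_k)$ are regular. By Lemma~\ref{lem:form}(i), so is any sequence obtained from $u_k,u_{k+1},y_k,y_{k+1}$ by applying a function with values in $[0,1]$ that vanishes at the origin and has Lipschitz constant at most $\delta^{-C}$. Products of regular sequences are regular. Since $f-u_{k-1}=t_{k-1}Lu_{k-1}$,
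\[
 \Big|\int\zeta_k(f-u_{k-1})\Big|\le\Lambda^{-1/2}\big(t_k\cE(\zeta_k)\big)^{1/2}\big(t_{k-1}\cE(u_{k-1})\big)^{1/2},
\]
and the same holds for $g$ and $y_{k-1}$. Thus every regular sequence satisfies
\begin{equation}\label{eq:swap}
 \sum_k\Big|\int\zeta_k(f-u_{k-1})\Big|+\sum_k\Big|\int\zeta_k(g-y_{k-1})\Big|\le\Err .
\end{equation}
Here $\Err$ denotes a quantity bounded by $\Lambda^{-1/2}\delta^{-C}|F|$. Only finitely many such terms occur, and we choose $C_3$ so that each is at most $\delta^p|F|$.

\smallskip
\emph{Step 1: points where the averages jump.}
We have $(I+t_kL)u_{k+1}=\Lambda^{-1}f+(1-\Lambda^{-1})u_{k+1}\ge0$. Apply Lemma~\ref{lem:form}(iv) with $h=u_k-e^\gamma u_{k+1}$ and $c=(e^\gamma-1)\alpha$. Since $(I+t_kL)h\le f$, this gives
\[
 (a_k-e^\gamma a_{k+1})_+\le A_k(f\one_{Z_k(\gamma)}).
\]
The left side is at least $\gamma\alpha$ where $a_k>e^{2\gamma}a_{k+1}$. By \eqref{eq:single},
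\[
 |E_1|\le\Big(\frac{\delta}{\gamma\alpha}\Big)^p\sum_k\int_{Z_k(\gamma)}f .
\]
The sequence $\zeta_k=\min\{1,(2\gamma^{-1}|\log(a_k/a_{k+1})|-1)_+\}$ is regular, and $\one_{Z_k(\gamma)}\le\zeta_k\le\one_{Z_k(\gamma/2)}$. By \eqref{eq:swap}, \eqref{eq:step} and Lemma~\ref{lem:jumps},
\[
 \sum_k\int_{Z_k(\gamma)}f\le\sum_k\int_{Z_k(\gamma/2)}(2a_k+d_{k-1})+\Err\le CM^2\ell|F| .
\]
Therefore
\begin{equation}\label{eq:E1}
 |E_1|\le CM^{p+2}\ell\,(\delta/\alpha)^p|F| .
\end{equation}

\smallskip
\emph{Step 2: scales at which both averages are large.}
Choose piecewise linear cutoffs $\varphi_k$, $\rho_k$ of $u_k$ and $\eta_k$ of $y_k$, with values in $[0,1]$, such that
\begin{align*}
 \varphi_k&=1\ \text{ if }2\alpha\le u_k\le200\alpha,&\varphi_k&=0\ \text{ unless }\alpha<u_k<201\alpha,\\
 \rho_k&=1\ \text{ if }u_k\ge\alpha/2,&\rho_k&=0\ \text{ if }u_k\le\alpha/4,\\
 \eta_k&=1\ \text{ if }y_k\ge2\beta,&\eta_k&=0\ \text{ if }y_k\le\beta .
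\end{align*}
Put $\xi_k=\varphi_{k+1}\eta_{k+1}$ and $J=\sum_k\int g\,\xi_k^2\rho_k$. By Remark~\ref{rem:eps}, $\varphi_k=0$ for large $k$, so $J<\infty$. We claim that
\begin{equation}\label{eq:J}
 J\le\ell|E_2|+C\ell(\delta/\alpha)^p|F| .
\end{equation}

Let $o_k(x)=\int|\xi_k(x)-\xi_k(z)|^2A_k(x,dz)$. Since $\xi_k$ is built at the scale $t_{k+1}$, Lemma~\ref{lem:form} gives $\sum_k\int o_k\le\Lambda^{-1}\delta^{-C}|F|$. Suppose that $\rho_k(x)>0$ and $o_k(x)<\alpha\xi_k(x)^2/32$. By Chebyshev's inequality, the set $\{\xi_k<\xi_k(x)/2\}$ has $A_k(x,\cdot)$-measure at most $\alpha/8$. As $u_k(x)>\alpha/4$ and $f\le1$, it follows that
\[
 A_k(\xi_k^{2/p}f)(x)\ge\big(\xi_k(x)/2\big)^{2/p}\,\alpha/8 .
\]
So at every point $\xi_k^2\rho_k\le C\alpha^{-p}\big(A_k(\xi_k^{2/p}f)\big)^p+32\,o_k/\alpha$. Integrating over $E_2$ and using \eqref{eq:single}, we get
\begin{equation}\label{eq:J1}
 J\le C(\delta/\alpha)^p\sum_k\int f\xi_k^2+\Err .
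\end{equation}

Where $\xi_k>0$ we have $a_{k+1}\le202\alpha$, and so $u_{k-1}\le C\alpha+2d_k+d_{k-1}$ by \eqref{eq:step}. Hence \eqref{eq:swap} and \eqref{eq:d} give
\begin{equation}\label{eq:J2}
 \sum_k\int f\xi_k^2\le C\alpha\sum_k\int\xi_k^2+C\ell|F| .
\end{equation}

Where $\xi_k>0$ we also have $a_{k+1}\ge2\alpha$ and $a_{k+1}'\ge2\beta$. Outside $Z_k\cup Z_k'\cup Z_{k-1}'$ this forces $u_k\ge\alpha/2$ and $y_{k-1}\ge\beta/2$. Thus
\[
 \xi_k^2\le2\beta^{-1}y_{k-1}\xi_k^2\rho_k+\alpha^{-1}d_k+\beta^{-1}(d_k'+d_{k-1}') .
\]
Applying \eqref{eq:swap} to $\xi_k^2\rho_k$, we obtain
\begin{equation}\label{eq:J3}
 \sum_k\int\xi_k^2\le\frac2\beta(J+\Err)+C\ell\Big(\frac{|F|}\alpha+\frac{|E_2|}\beta\Big).
\end{equation}
Since $(\delta/\alpha)^p\alpha/\beta=1/C_1$, the estimates \eqref{eq:J1}--\eqref{eq:J3} combine to give
\[
 J\le\frac C{C_1}\big(J+\ell|E_2|\big)+C\ell(\delta/\alpha)^p|F|,
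\]
with $C$ independent of $C_1$. Choosing $C_1$ large proves \eqref{eq:J}.

\smallskip
\emph{Step 3: the stopping time.}
Let $x\in E_2$, and let $j$ be the largest index with $u_j(x)>200\alpha$. Since $x\notin E_1$, for $1\le i\le M+1$ we have $a_{j+i}(x)\ge e^{-2\gamma i}a_j(x)\ge201e^{-4}\alpha\ge3\alpha$. So $\varphi_{i+1}(x)=\rho_i(x)=1$ for the $M$ indices $j<i\le j+M$. Define
\[
 \Theta_k=\min\Big\{1,\frac1M\sum_{i\ge k}\varphi_{i+1}^2\rho_i\Big\},\qquad\pi_k=\Theta_k-\Theta_{k+1}.
\]
Then $0\le\pi_k\le M^{-1}\varphi_{k+1}^2\rho_k$ and $\sum_k\pi_k=\Theta_0$. Moreover, $\Theta_0=1$ on $E_2$, and $\Theta_0=0$ where $A^*f\le\alpha$. Lemma~\ref{lem:form}(i) gives
\[
 \big(t_k\cE(\Theta_k)\big)^{1/2}\le\frac C\alpha\sum_{i\ge k}\Lambda^{-(i-k)/2}\big(t_i\cE(u_i)\big)^{1/2},
\]
so $(\pi_k)$ is regular by Young's inequality. Hence $\pi_k(1-\eta_{k+1}^2)$ is regular as well. By \eqref{eq:swap},
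\begin{align*}
 |E_2|&=\sum_k\int g\,\pi_k\eta_{k+1}^2+\sum_k\int g\,\pi_k(1-\eta_{k+1}^2)\\
 &\le\frac JM+\sum_k\int y_{k-1}\pi_k(1-\eta_{k+1}^2)+\Err .
\end{align*}
Where $\eta_{k+1}<1$ we have $a_{k+1}'\le3\beta$, and so $y_{k-1}\le12\beta+2d_k'+d_{k-1}'$. Using $\pi_k\le1/M$, (A) and \eqref{eq:d}, we bound the last sum by
\[
 12\beta\int\Theta_0+\frac{C\ell}M|E_2|\le\frac{C\beta}\alpha|F|+\frac{C\ell}M|E_2| .
\]
Together with \eqref{eq:J}, this yields
\[
 |E_2|\le\frac{C\ell}M|E_2|+C(\delta/\alpha)^p|F| .
\]
Choose $C_2$ so that $C\ell/M\le1/2$. Then $|E_2|\le C(\delta/\alpha)^p|F|$. In view of \eqref{eq:E1}, this proves \eqref{eq:goal}.
\end{proof}

\begin{corollary}\label{cor:abel}
Let $1<p<\infty$, $0<\theta<1$ and $[w]_p\le N$. Then $A^*$ is bounded on $L^p(w^\theta)$. Moreover, for all sequences $s_k>0$ and $f_k$,
\begin{equation}\label{eq:vector}
 \Big\|\Big(\sum_k|A_{s_k}f_k|^2\Big)^{1/2}\Big\|_{L^p(w^\theta)}\le C\Big\|\Big(\sum_k|f_k|^2\Big)^{1/2}\Big\|_{L^p(w^\theta)} .
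\end{equation}
The constants depend only on $p$, $\theta$ and $N$.
\end{corollary}

\begin{proof}
Let $j=k-l\ge1$ and let $F\subset X_l$ have finite measure. By \eqref{eq:levels} and Proposition~\ref{prop:twosets},
\begin{equation}\label{eq:abel-levels}
 |\{x\in X_k:A^*\one_F(x)>\alpha\}|\le Cj^{p+4}2^{-j}\alpha^{-p}|F| .
\end{equation}
For the finitely many $j$ with $2N^p2^{-j}>2^{-p}$, this follows from (A) instead. Lemma~\ref{lem:levels} now shows that $A^*$ is bounded on $L^p(w^\theta)$. This gives \eqref{eq:vector} with $\ell^\infty$ in place of $\ell^2$. The same result for $w^{1-p'}\in\cA_{p'}(L)$ gives it with $\ell^1$, by duality. Interpolation gives \eqref{eq:vector}.
\end{proof}

\section{The functional calculus}\label{sec:calculus}

In this section $t_k=2^kt_0$, where $t_0>0$ is arbitrary, and $A_k=A_{t_k}$. Put
\[
 \psi(z)=\frac z{(1+z)(1+2z)},\qquad\psi_k=\psi(t_kL)=A_k-A_{k+1}=t_kLA_kA_{k+1}.
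\]
We also use the symmetric sub-Markovian operators $P_k=\frac12(I+A_k)$. They satisfy $A_k=P_kA_{k-1}$. For $i\le k$, let
\begin{equation}\label{eq:Pik}
 P_{i,k}=P_k\cdots P_{i+1}=(I+t_iL)A_k=2^{i-k}I+(1-2^{i-k})A_k .
\end{equation}

\subsection{A good-$\lambda$ inequality}

Let $f=\one_F$ with $|F|<\infty$, and let $\lambda>0$. Put $u_k=A_kf$ and $U_k=\min(u_k,\lambda)$, and define
\[
 \nu_0=U_0,\qquad\nu_k=U_k-P_kU_{k-1}\quad(k\ge1).
\]
Then $0\le\nu_k\le\lambda$, and
\begin{equation}\label{eq:U}
 U_k=\sum_{i=0}^kP_{i,k}\nu_i .
\end{equation}
The functions $H_k=u_k-U_k\ge0$ satisfy $H_0+\nu_0=u_0$ and $H_k+\nu_k=P_kH_{k-1}$. Integrating and summing, we get $\sum_k\|\nu_k\|_1\le|F|$.

\begin{lemma}\label{lem:sigma}
Let $2\le r<\infty$ and $n\ge0$. Then $\sigma=\sum_{k=0}^n\nu_k$ satisfies $\|\sigma\|_r^r\le C_r\lambda^{r-2}|F|$.
\end{lemma}

\begin{proof}
If $\lambda\ge1$, then $\sigma=u_0$ and the bound is clear. Let $\lambda<1$, and from now on put $\nu_k=0$ for $k\notin[0,n]$. For an integer $l\ge0$, we compare $\sigma$ with $\sigma_l=\sum_kA_{k-l}\nu_k$.

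We first bound the moments of $\sigma_l$, following the classical argument for increasing processes~\cite{Garsia}. By \eqref{eq:Pik} and \eqref{eq:U}, $A_k\sum_{i<k}\nu_i\le2\lambda$ for all $k$. Put $\xi_j=\nu_{j+l}$. Then
\[
 \sum_{j\le k}P_{j,k}\xi_j\le2\lambda+A_k\sum_{i\le k+l}\nu_i\le(l+5)\lambda=:D .
\]
Let $W_j=\sum_{k\ge j}P_{j,k}\xi_k$, so that $W_j=\xi_j+P_{j+1}W_{j+1}$. For an integer $q\ge1$, convexity and Jensen's inequality give $W_j^q\le q\,\xi_jW_j^{q-1}+P_{j+1}(W_{j+1}^q)$. Iterating, we obtain
\[
 W_j^q\le q\sum_{k\ge j}P_{j,k}(\xi_kW_k^{q-1}).
\]
By symmetry of $P_{j,k}$, the numbers $I_q=\sum_j\int\xi_jW_j^q\,d\mu$ therefore satisfy $I_q\le qDI_{q-1}$, and $I_0\le|F|$. Since $\sigma_l=A_{-l}W_{-l}$, we conclude that
\begin{equation}\label{eq:moments}
 \|\sigma_l\|_q^q\le\|W_{-l}\|_q^q\le qI_{q-1}\le q!\,D^{q-1}|F| .
\end{equation}

Next, $P_k$ does not increase $\cE$, and $\cE(U_k)\le\cE(u_k)$. So $\sum_kt_k\cE(\nu_k)\le C|F|$ by Lemma~\ref{lem:form}(iii). For $h\in L^2(\mu)$, the same lemma gives
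\[
 |\langle\sigma-\sigma_l,h\rangle|=\Big|\sum_kt_{k-l}\,\cE(\nu_k,A_{k-l}h)\Big|\le C2^{-l/2}|F|^{1/2}\|h\|_2 .
\]
Thus $\|\sigma-\sigma_l\|_2^2\le C2^{-l}|F|$. Given $s\ge1$, take $l=\lfloor\sqrt s\rfloor$. By this bound and \eqref{eq:moments},
\[
 |\{\sigma>2s\lambda\}|\le q!\Big(\frac{l+5}s\Big)^q\frac{|F|}\lambda+\frac{C2^{-l}|F|}{s^2\lambda^2}\le C_qs^{-q/2}\lambda^{-2}|F| .
\]
Take $q>2r$ and integrate in $s$. The set $\{\sigma\le2\lambda\}$ contributes at most $(2\lambda)^{r-1}\|\sigma\|_1\le(2\lambda)^{r-1}|F|$.
\end{proof}

\begin{proposition}\label{prop:goodlambda}
Let $S=\sum_{k=0}^{n-1}\varepsilon_k\psi_k$ with $\varepsilon_k=\pm1$. For $2\le r<\infty$ and $\alpha,\lambda>0$,
\[
 |\{|S\one_F|>\alpha,\ A^*\one_F\le\lambda\}|\le C_r\,\alpha^{-r}\lambda^{r-2}|F| .
\]
\end{proposition}

\begin{proof}
Where $A^*f\le\lambda$ we have $u_k=U_k$ for all $k$. There $Sf$ coincides with the function $G=\sum_{k=0}^{n-1}\varepsilon_k(U_k-U_{k+1})$. By Lemma~\ref{lem:sigma}, it suffices to show that $\|G\|_r\le C_r\|\sigma\|_r$. From \eqref{eq:Pik} and \eqref{eq:U},
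\[
 G=\sum_{i=0}^{n-1}S_i\nu_i-\sum_{k=0}^{n-1}\varepsilon_k\nu_{k+1},
 \qquad S_i=(I+t_iL)\sum_{k=i}^{n-1}\varepsilon_k\psi_k .
\]
The $S_i$ are self-adjoint and $\nu_i\ge0$. Hence $|\langle G,h\rangle|\le\int\sigma\,(|h|+\sup_i|S_ih|)\,d\mu$, and we need only bound $\sup_i|S_ih|$ in $L^{r'}(\mu)$. We have
\[
 S_i-A_iS=\sum_{k\ge i}\varepsilon_k(I+A_i)\,t_iL\psi_k-\sum_{k<i}\varepsilon_kA_i\psi_k,
\]
where
\[
 t_iL\psi_k=2^{i-k-1}(I-A_k)(I-A_{k+1}),\qquad A_i\psi_k=2^{k-i}(I-A_i)A_kA_{k+1}.
\]
With $\cM h=|h|+A^*h$, this gives the Cotlar-type inequality
\[
 \sup_i|S_ih|\le\cM(Sh)+C\cM^3h .
\]
The symbol of $S$ is bounded on $\Sigma_{\pi/2}$ by an absolute constant. So the right side is bounded in $L^{r'}(\mu)$, by (A) and (B).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Write $Y=L^p(w^\theta)$. Its dual with respect to $\mu$ is $Y'=L^{p'}\big((w^{1-p'})^\theta\big)$.

\smallskip
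\emph{Step 1: square functions.}
Let $S$ be as in Proposition~\ref{prop:goodlambda}. By (B), it is bounded on every $L^r(\mu)$, $1<r<\infty$. Fix $\theta<\kappa<1$ and $0<\epsilon<(1-\kappa)/p$. Let $j=k-l\ge1$ and $F\subset X_l$. Apply \eqref{eq:abel-levels} and Proposition~\ref{prop:goodlambda} at the level $\lambda=2^{-\epsilon j}\alpha$. We get
\[
 |\{x\in X_k:|S\one_F|>\alpha\}|\le Cj^{p+4}2^{-(1-\epsilon p)j}\alpha^{-p}|F|+C_r2^{-\epsilon(r-2)j}\alpha^{-2}|F| .
\]
If $2^{-Bj}\le\alpha\le2^{Bj}$, then $\alpha^{-2}\le2^{B|p-2|j}\alpha^{-p}$. So \eqref{eq:rwt} holds once $r$ is large. By Lemma~\ref{lem:levels}, $S$ is bounded on $Y$, uniformly in $t_0$, $n$ and the signs. Khintchine's inequality now gives
\begin{equation}\label{eq:square}
 \Big\|\Big(\sum_{k\in\Z}|\psi(2^k\tau L)f|^2\Big)^{1/2}\Big\|_Y\le C\|f\|_Y,\qquad\tau>0 .
\end{equation}
The same holds on $Y'$, since $w^{1-p'}\in\cA_{p'}(L)$.

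\smallskip
\emph{Step 2: sectors larger than the half-plane.}
This is the usual passage from square functions to a functional calculus~\cite{CDMY}. Let $\pi/2<\varphi<\vartheta<\pi$, $c=|\cos\varphi|$ and $m\in H^\infty(\Sigma_\vartheta)$. If $z=\rho e^{\pm i\varphi}$, then $(L-z)^{-1}=\int_0^\infty e^{sz}T_s\,ds$. By positivity, $|(L-z)^{-1}h|\le(c\rho)^{-1}A_{1/(c\rho)}|h|$. Cauchy's formula on $\partial\Sigma_\varphi$ therefore gives
\begin{equation}\label{eq:cauchy}
 |m(L)\psi(tL)h|\le C\|m\|_\infty\int_0^\infty\psi(s)\,A_{t/(cs)}|h|\,\frac{ds}s .
\end{equation}
Let $c_0^{-1}=\int_0^\infty\psi(s)^3\,ds/s$. By the spectral theorem,
\[
 \langle m(L)f,g\rangle=c_0\int_1^2\sum_{k\in\Z}\big\langle m(L)\psi(2^k\tau L)\,\psi(2^k\tau L)f,\ \psi(2^k\tau L)g\big\rangle\,\frac{d\tau}\tau .
\]
Apply the Cauchy--Schwarz inequality in $k$ and H\"older's inequality in $X$. Then use \eqref{eq:cauchy}, Minkowski's inequality, \eqref{eq:vector}, and \eqref{eq:square} on $Y$ and on $Y'$. We obtain
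\begin{equation}\label{eq:large}
 \|m(L)\|_{Y\to Y}\le C_\vartheta\|m\|_{H^\infty(\Sigma_\vartheta)},\qquad\pi/2<\vartheta<\pi .
\end{equation}

\smallskip
\emph{Step 3: reducing the angle.}
Fix $\theta<\theta_1<1$. By \eqref{eq:large} for the exponent $\theta_1$, the norm of $L^{i\gamma}$ on $L^p(w^{\theta_1})$ is at most $C_\vartheta e^{\vartheta|\gamma|}$ for every $\vartheta>\pi/2$. By (B), its norm on $L^p(\mu)$ is at most $Ce^{\omega_p|\gamma|}$ for some $\omega_p<\pi/2$. Taking $\vartheta$ close to $\pi/2$ and using (C), we find $\omega_0=\omega_0(p,\theta)<\pi/2$ such that
\begin{equation}\label{eq:BIP}
 \|L^{i\gamma}\|_{Y\to Y}\le Ce^{\omega_0|\gamma|},\qquad\gamma\in\R .
\end{equation}
Let $\omega_0<\omega<\pi/2$ and $m\in H^\infty(\Sigma_\omega)$. We argue as in \cite{CDMY}. Take an entire function $\chi$ with $\widehat\chi\in C_c^\infty(\R)$ and $\sum_{n\in\Z}\widehat\chi(\cdot-n)=1$, and put
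\[
 m_n(e^\zeta)=\int_\R\chi(\zeta-y)e^{-iny}m(e^y)\,dy .
\]
Moving the line of integration gives $\|m_n\|_{H^\infty(\Sigma_{3\pi/4})}\le Ce^{-\omega|n|}\|m\|_{H^\infty(\Sigma_\omega)}$. Also $m(x)=\sum_nx^{in}m_n(x)$ for $x>0$. Summing \eqref{eq:large} and \eqref{eq:BIP} over $n$ proves \eqref{eq:calc}.

\smallskip
\emph{Step 4: the heat maximal operator.}
We use Cowling's Mellin transform argument~\cite{Cowling}. For $x>0$,
\[
 e^{-x}-\frac1{1+x}=\frac1{2\pi}\int_\R\Gamma(-i\gamma)\big(1-\Gamma(1+i\gamma)\big)x^{i\gamma}\,d\gamma,
\]
and the coefficient of $x^{i\gamma}$ is bounded by $Ce^{-\pi|\gamma|/2}$. Hence
\[
 T^*f\le A^*f+C\int_\R e^{-\pi|\gamma|/2}|L^{i\gamma}f|\,d\gamma .
\]
Corollary~\ref{cor:abel} and \eqref{eq:BIP} give \eqref{eq:max}. \qed

\section{Riesz transforms and commutators}\label{sec:riesz}

\subsection{Weighted estimates for the Riesz transform}

Here $L=\cL$ is the operator \eqref{eq:drift}, so that $\cE(h)=\int|\nabla h|^2\,d\mu$. The Riesz transform is taken to be zero on $\ker\cL$. It is a contraction on $L^2(\mu)$. By \cite[Section 5]{CJLL}, it is bounded on $L^r(\mu)$ for $1<r\le2$, with a constant depending only on $r$.

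As in \cite{OSS,CJLL}, the next lemma exploits the locality of the gradient. Instead of solving an obstacle problem, we truncate the heat flow. This makes the exceptional set a level set of $T^*f$.

\begin{lemma}\label{lem:riesz}
Let $f=\one_F$ with $|F|<\infty$. For all $\alpha,\lambda>0$,
\[
 |\{|Rf|>\alpha,\ T^*f\le\lambda\}|\le C\alpha^{-2}\lambda\log(2+1/\lambda)\,|F| .
\]
\end{lemma}

\begin{proof}
For $\lambda\ge1/2$ this follows from the $L^2$ bound, so let $\lambda<1/2$. Choose $\phi\in C^2[0,\infty)$ with $\phi(s)=s$ on $[0,\lambda]$, $\phi'=0$ on $[2\lambda,\infty)$, $0\le\phi'\le1$ and $|\phi''|\le C/\lambda$. Put $u_t=T_tf$ and $U_t=\phi(u_t)$. Then $Rf$ is the $L^2$ limit of $\pi^{-1/2}\int_\epsilon^{1/\epsilon}t^{-1/2}\nabla u_t\,dt$ as $\epsilon\to0$. Where $T^*f\le\lambda$, we have $\nabla u_t=\nabla U_t$ for all $t$. Moreover,
\[
 \Big\|\int_\epsilon^{1/\epsilon}t^{-1/2}\nabla U_t\,dt\Big\|_2^2\le2\int_0^1\rho^{-1/2}Q(\rho)\,d\rho,
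 \qquad Q(\rho)=\int_0^\infty|\cE(U_t,U_{\rho t})|\,dt .
\]
By Chebyshev's inequality and Fatou's lemma, it suffices to bound the right side by $C\lambda\log(1/\lambda)|F|$.

Let $\Phi(s)=\int_0^s\phi$. Then $\cE(U_t)\le\int\phi'(u_t)|\nabla u_t|^2\,d\mu=-\frac d{dt}\int\Phi(u_t)\,d\mu$. Hence $\int_0^\infty\cE(U_t)\,dt\le2\lambda|F|$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:Q1}
 Q(\rho)\le2\rho^{-1/2}\lambda|F| .
\end{equation}
For small $\rho$ we need another bound. Put $h=U_{\rho t}-U_t$, so that $|h|\le\min(2\lambda,|u_{\rho t}-u_t|)$. The chain rule gives
\[
 \cE(U_t,h)=\langle\cL u_t,\phi'(u_t)h\rangle-\int\phi''(u_t)\,h\,|\nabla u_t|^2\,d\mu .
\]
Therefore $|\cE(U_t,U_{\rho t})|\le\|\cL u_t\|_2\|u_{\rho t}-u_t\|_2+C\cE(u_t)$. By the spectral theorem,
\[
 \int_0^\infty\big(t\|\cL u_t\|_2^2+\cE(u_t)\big)\,dt\le|F|,\qquad
 \int_0^\infty\|u_{\rho t}-u_t\|_2^2\,\frac{dt}t\le\log(1/\rho)|F| .
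\]
Consequently,
\begin{equation}\label{eq:Q2}
 Q(\rho)\le C\big(1+\log(1/\rho)\big)^{1/2}|F| .
\end{equation}
Use \eqref{eq:Q1} for $\rho>\lambda^4$ and \eqref{eq:Q2} for $\rho\le\lambda^4$.
\end{proof}

\begin{theorem}\label{thm:riesz}
Let $1<s<2$, $p=s/(2-s)$ and $[w]_p\le N$. For $0<\theta<1-s/2$, the Riesz transform is bounded on $L^s(w^\theta)$, with a norm depending only on $s$, $\theta$ and $N$.
\end{theorem}

\begin{proof}
Choose $\kappa$ and $\theta_1<1$ with $\theta<\kappa<\theta_1(1-s/2)$. Let $j=k-l\ge1$, $F\subset X_l$ and $d=2^{-\theta_1j}$. Theorem~\ref{thm:main} for $w^{\theta_1}$ gives
\[
 |\{x\in X_k:T^*\one_F>\lambda\}|\le Cd\lambda^{-p}|F| .
\]
Combine this with Lemma~\ref{lem:riesz} for $\lambda=d^{1-s/2}\alpha^{2-s}$. For this choice,
\[
 d\lambda^{-p}=\alpha^{-2}\lambda=d^{1-s/2}\alpha^{-s},
\]
and $\log(2+1/\lambda)\le Cj$ when $\alpha\ge2^{-Bj}$. Thus
\[
 |\{x\in X_k:|R\one_F|>\alpha\}|\le Cj\,d^{1-s/2}\alpha^{-s}|F|\le C2^{-\kappa j}\alpha^{-s}|F| .
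\]
Now apply Lemma~\ref{lem:levels} with $s$ in place of $p$, $1<p_0<s$ and $p_1=2$.
\end{proof}

\subsection{Commutators}

Let $L$ again generate an arbitrary symmetric sub-Markovian semigroup.

\begin{definition}
For a real measurable function $b$, set
\[
 \|b\|_{\BMO_L}=\inf\{\kappa>0:[e^{b/\kappa}]_2\le2\}.
\]
We write $b\in\BMO_L$ if this number is finite.
\end{definition}

Since $[w^\theta]_2\le[w]_2^\theta$, we have $b\in\BMO_L$ if and only if $e^{\epsilon b}\in\cA_2(L)$ for some $\epsilon>0$. On $\R^n$ this is the classical description of BMO.

Let $\ad_b(S)=[b,S]=bS-Sb$, and let $\ad_b^k$ denote its iterates. We test these operators on bounded functions supported in sets of finite measure on which $b$ is bounded.

\begin{theorem}\label{thm:comm}
Let $1<p<\infty$. There are $C$ and $\omega<\pi/2$, depending only on $p$, with the following properties.
\begin{enumerate}[label=\rm(\roman*)]
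\item For all $k\ge1$ and $m\in H^\infty(\Sigma_\omega)$,
\[
 \|\ad_b^k(m(L))\|_{p\to p}\le k!\,\big(C\|b\|_{\BMO_L}\big)^k\|m\|_\infty .
\]
\item Conversely, if $\|\ad_b^k(A_t)\|_{p\to p}\le k!\,\kappa^k$ for all $k\ge1$ and $t>0$, then $\|b\|_{\BMO_L}\le C\kappa$.
\item If $L=\cL$ is given by \eqref{eq:drift} and $p<2$, then for all $k\ge1$,
\[
 \|\ad_b^k(R)\|_{p\to p}\le k!\,\big(C\|b\|_{\BMO_\cL}\big)^k .
\]
If $R$ is bounded on $L^q(\mu)$ for some $q>2$, this holds for all $1<p<q$, with $C$ depending also on $q$ and $\|R\|_{q\to q}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\kappa>\|b\|_{\BMO_L}$. By duality, $[e^{\pm b/\kappa}]_2\le2$. Interpolation with $L^1(\mu)$ or $L^\infty(\mu)$ shows that, for each $1<r<\infty$, there is $c_r>0$ with $[e^{xb}]_r\le2$ for $|x|\le c_r/\kappa$. Let $S$ be $m(L)$ with $\|m\|_\infty\le1$, or $R$ when $p<2$. By Theorems~\ref{thm:main} and~\ref{thm:riesz}, there is $c>0$ such that
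\[
 \|e^{zb}Se^{-zb}\|_{p\to p}\le C,\qquad z\in\mathbb C,\ |z|\le c/\kappa .
\]
If $R$ is bounded on $L^q(\mu)$, then (C) extends this bound to $1<p<q$. On test functions,
\[
 e^{zb}Se^{-zb}=\sum_{k\ge0}\frac{z^k}{k!}\ad_b^k(S).
\]
As in~\cite{CRW}, Cauchy's estimates give (i) and (iii).

Under the hypothesis of (ii), the same series gives $\|e^{xb}A_te^{-xb}\|_{p\to p}\le2$ for $x=1/(2\kappa)$. That is, $[e^{pxb}]_p\le2$. Interpolation with $L^1(\mu)$ or $L^\infty(\mu)$ yields $[e^{cb/\kappa}]_2\le2$ for some $c=c(p)>0$.
\end{proof}

\subsection{The constant drift}

Following \cite{BL}, let $\BMO_{\rm loc}$ be the space of functions on $\R^n$ with bounded mean oscillation on balls of radius at most $1$. For such balls it does not matter whether we use $e^{2x_1}dx$ or Lebesgue measure. In this subsection constants may depend on $n$.

\begin{proposition}\label{prop:model}
Let $\cL$ and $\mu$ be given by \eqref{eq:model}.
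\begin{enumerate}[label=\rm(\roman*)]
\item A real function belongs to $\BMO_\cL$ if and only if it belongs to $\BMO_{\rm loc}$.
\item Let $1<p<\infty$ and $w=e^{-2x_1}$. Then $T_t$ is a contraction on $L^p(w)$. However, $T^*$ is unbounded on $L^p(w)$, and \eqref{eq:calc} fails for $\theta=1$ and every $\omega<\pi/2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $h_t$ be the Gaussian kernel of $e^{t\Delta}$.

(i) Multiplication by $e^{x_1}$ maps $L^2(\mu)$ isometrically onto $L^2(dx)$, and it turns $T_t$ into $e^{-t}e^{t\Delta}$. Let $b\in\BMO_{\rm loc}$, and let $b_1$ be a smooth mollification of $b$ at scale $1$. Then $b_1$ is Lipschitz and $b_2=b-b_1\in\BMO(\R^n)$. For small $\epsilon>0$ we have $e^{2\epsilon b_2}\in A_2(\R^n)$ and
\[
 e^{-t}e^{\epsilon|b_1(x)-b_1(y)|}h_t(x-y)\le Ch_{2t}(x-y).
\]
Hence $e^{\epsilon b}T_te^{-\epsilon b}$ is uniformly bounded on $L^2(\mu)$, and $b\in\BMO_\cL$.

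Conversely, let $e^{\epsilon b}\in\cA_2(\cL)$, and let $B$ be a ball of radius $r\le1$. After the same conjugation, the kernel of $A_{r^2}$ is at least $cr^{-n}$ on $B\times B$. It follows that $\int_Be^{\epsilon b}\,dx\int_Be^{-\epsilon b}\,dx\le Cr^{2n}$, with $C$ independent of $B$. This implies $b\in\BMO_{\rm loc}$.

(ii) Here $L^p(w)=L^p(dx)$, and $T_tf(x)=\int h_t(y-x-2te_1)f(y)\,dy$ is a contraction on this space. Let $f$ be the indicator of $[0,r]^n$, where $r\ge1$. For $x\in[-r^2,0]\times[0,r]^{n-1}$, choose $2t=r/2-x_1$. Then $t\le r^2$ and $T_tf(x)\ge c$. So $\int(T^*f)^p\,dx\ge cr^{n+1}$, whereas $\int f^p\,dx=r^n$.

Finally, $\cL$ is the Fourier multiplier with symbol $|\xi|^2-2i\xi_1$. Evaluating at $\xi=t^{-1/2}e_1$ shows that the norm of $t\cL T_t$ on $L^p(dx)$ is at least $c\sqrt t$. The functions $tze^{-tz}$, however, are uniformly bounded on $\Sigma_\omega$ when $\omega<\pi/2$.
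\end{proof}

For \eqref{eq:model}, $R$ is bounded on every $L^q(\mu)$, $1<q<\infty$, by~\cite{LM}. So Theorem~\ref{thm:comm} contains the sufficiency part of the commutator theorem in~\cite{BL}.

\section{General positive semigroups}\label{sec:general}

We now drop the sub-Markov property. The definition of $[w]_q$ still makes sense, and so does Remark~\ref{rem:eps} on passing from $L+\varepsilon$ to $L$.

\begin{theorem}\label{thm:general}
Let $L$ be a nonnegative self-adjoint operator on $L^2(\mu)$ such that $T_t=e^{-tL}$ preserves positivity. Let $1\le q<\infty$, $[w]_q\le N$ and $0<\theta<1$, and put
\[
 \frac1p=\frac{1-\theta}2+\frac\theta q .
\]
Then $T^*$ is bounded on $L^p(w^{\theta p/q})$, and $L$ has a bounded $H^\infty(\Sigma_\omega)$ calculus on this space for some $\omega<\pi/2$. The bounds and the angle depend only on $q$, $\theta$ and $N$.

In particular, if $\sup_{t>0}\|T_t\|_{q\to q}<\infty$ for some $1\le q<2$, then both conclusions hold on $L^p(\mu)$ for every $q<p<q'$.
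\end{theorem}

\begin{proof}
Suppose first that $T_t$ is sub-Markovian. Choose $\theta_1\in(\theta,1)$ so close to $\theta$ that the number $r$ defined by $1/p=(1-\theta_1)/r+\theta_1/q$ lies in $(1,\infty)$. This is possible because $r=2$ when $\theta_1=\theta$. By (C), $[w^{\theta_1p/q}]_p\le N^{\theta_1}$. Theorem~\ref{thm:main}, with the exponent $\theta/\theta_1$, gives the result.

In general we use Doob's transform. It suffices to treat $L+\varepsilon$ with bounds independent of $\varepsilon>0$. Fix a strictly positive $h_0\in L^2(\mu)$, and put $h=\int_0^\infty e^{-\varepsilon t}T_th_0\,dt$. Then $e^{-\varepsilon t}T_th\le h$. Also $h>0$ almost everywhere, since $T_th_0\to h_0$ in $L^2(\mu)$ as $t\to0$. Therefore
\[
 \widetilde T_tf=h^{-1}e^{-\varepsilon t}T_t(hf)
\]
is a symmetric sub-Markovian semigroup on $L^2(\widetilde\mu)$, where $d\widetilde\mu=h^2d\mu$.

Let $\widetilde w=wh^{q-2}$. The map $f\mapsto f/h$ is an isometry from $L^q(w\,d\mu)$ onto $L^q(\widetilde w\,d\widetilde\mu)$. So $[\widetilde w]_q\le N$ for the new semigroup. Since $(q-2)\theta p/q=p-2$, the same map is an isometry from $L^p(w^{\theta p/q}d\mu)$ onto $L^p(\widetilde w^{\theta p/q}d\widetilde\mu)$. It intertwines the two maximal operators and the two functional calculi. The sub-Markovian case now gives the first assertion.

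For the last assertion, duality and interpolation show that $T_t$ is uniformly bounded on $L^{q_1}(\mu)$ for every $q\le q_1<q'$. Apply the first assertion with $w=1$ and a suitable $q_1$.
\end{proof}

\begin{remark}
Theorem~\ref{thm:general} applies to any nonnegative Schr\"odinger operator $\cL+W$ defined by quadratic forms, with a real potential $W$ of either sign, on any manifold. The maximal and multiplier theorems then hold in the interior of the interval of exponents for which $e^{-t(\cL+W)}$ is uniformly bounded.

Positivity cannot be omitted, by a standard example. List the trigonometric system on the circle as $e_0,e_1,\dots$, in the order $1,e^{ix},e^{-ix},e^{2ix},\dots$, and let $Le_k=2^ke_k$. This system is a Schauder basis of $L^p$ for $1<p<\infty$, so $e^{-tL}$ is uniformly bounded on these spaces. A bounded $H^\infty$ calculus would make the basis unconditional, which is false for $p\ne2$.
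\end{remark}

\end{document}
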